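# Central Values and Critical Zeros of Exterior Square $L$-functions on $\mathrm{GL}(2r)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n$ be even. For a family of Hecke–Maass cusp forms on $\mathrm{GL}(n)$ ramified at a large prime, we evaluate the twisted second moment of the exterior square $L$-function with a power saving. We deduce that a positive proportion of these $L$-functions do not vanish at the central point, and that a positive proportion of their zeros of bounded height lie on the critical line. The results are unconditional, and in the applications the forms are counted without weights.

**Contents.** 1. Introduction. 2. Preliminaries on Automorphic Forms. 3. The Orthogonality Relation. 4. Bounds for the Period. 5. Proof of Theorem 1.1. 6. The Mollifier. 7. The Harmonic Weights. 8. Proof of Theorem 1.4.

## 1. Introduction

### 1.1. Symmetry types and their consequences

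The symmetry type of a family of $L$-functions, in the sense of Katz and Sarnak [KS], predicts the distribution of low-lying zeros, the growth of moments, and the frequency of central vanishing. Goldfeld and Kontorovich [GK13] determined it for $\mathrm{GL}(3)$ Maass forms and two of their functorial lifts, assuming the Riemann hypothesis and the Ramanujan conjectures. For extensions to $\mathrm{GL}(n)$ see [MT, GSW]. The test functions allowed in these works are too restricted to give non-vanishing, and nothing is proved about where the zeros lie.

Unconditional results of that kind usually require a second moment. Positive proportions of non-vanishing are known for symmetric squares on $\mathrm{GL}(2)$ [Bl08, Kh] and for standard $L$-functions on $\mathrm{GL}(3)$ [HLX, WW]. Critical zeros of Dirichlet twists of a $\mathrm{GL}(3)$ form are found in [CKLT]. For symmetric squares on $\mathrm{GL}(3)$, the first moment was evaluated by Blomer and Comtat [BC] and by Linn [Li].

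Here we treat a lifted family in arbitrarily high rank: the exterior square on $\mathrm{GL}(n)$, $n$ even, which has degree $n(n-1)/2$. We obtain

1. the second moment, with the main term predicted for a unitary family,
2. non-vanishing for a positive proportion of the forms, and
3. a positive proportion of zeros on the critical line.

For $n\ge6$ these $L$-functions are not known to be automorphic.

### 1.2. The family

Let $n=2r\ge4$ and $G=\mathrm{GL}(n)$, acting on row vectors with basis $e_1,\dots,e_n$. For a prime $q>3$ put
$$K_1(q)=\{k\in G(\mathbb Z_q):e_nk\equiv e_n \bmod q\}.$$
Let $\psi$ be the standard character of $\mathbb A/\mathbb Q$.

To remove the continuous spectrum we fix a condition at $3$. Let $\mathfrak A$ and $\mathfrak P$ consist of the matrices in $M_n(\mathbb Z_3)$ that are upper triangular and strictly upper triangular modulo $3$, respectively. Put $I=1+\mathfrak P$. Define $\Pi$ by $e_i\Pi=e_{i+1}$ for $i<n$ and $e_n\Pi=3e_1$, and define a character of $\pm I$ by
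$$\chi(\pm(1+X))=\pm\psi_3\big(\tfrac13\operatorname{tr}(\Pi^{-1}X)\big).$$

Let $\mathcal H_q$ be the subspace of $L^2(G(\mathbb Q)\mathbb R_+\backslash G(\mathbb A))$ fixed by $O(n)$, $K_1(q)$ and $G(\mathbb Z_p)$ for $p\nmid 3q$, on which $\pm I$ acts by $\chi$. This space is cuspidal. Our family $\mathcal F(q)$ is the set of cuspidal representations that meet it.

A member $\pi$ has a spectral parameter $\mu_\pi$ in
$$\mathcal U=\Big\{\mu\in\mathbb C^n:\ \sum\mu_i=0,\ |\Re\mu_i|\le\tfrac12,\ -\bar\mu\text{ is a permutation of }\mu\Big\}\Big/S_n .$$
It has Satake parameters $|\alpha_i(p)|\le p^{1/2}$, with $\alpha_n(q)=0$ and all $\alpha_i(3)=0$. Put $\Gamma_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2)$ and
$$L(s,\wedge^2\pi)=\prod_p\prod_{i<j}\Big(1-\frac{\alpha_i(p)\alpha_j(p)}{p^s}\Big)^{-1}=\sum_m\frac{\lambda_\pi(m)}{m^s},$$
$$\Gamma(s,\mu)=\prod_{i<j}\Gamma_{\mathbb R}(s+\mu_i+\mu_j),\qquad \Lambda_\pi(s)=\Gamma(s,\mu_\pi)L(s,\wedge^2\pi).$$
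As we recall in §2, $\Lambda_\pi$ is entire and
$$\Lambda_\pi(s)=\varepsilon_\pi C^{1/2-s}\,\overline{\Lambda_\pi(1-\bar s)},\qquad |\varepsilon_\pi|=1,\quad C=3^{a}q^{n-1},\tag{1.1}$$
where $a$ depends only on $n$.

### 1.3. The second moment

The harmonic weight is $w_\pi=1/(q^n\mathcal L_\pi)$, where
$$\mathcal L_\pi=\prod_{i,j}\Gamma_{\mathbb R}(1+\mu_i-\mu_j)\cdot\operatorname*{Res}_{s=1}D_\pi(s),\qquad D_\pi(s)=\prod_p\prod_{i,j}\Big(1-\frac{\alpha_i(p)\overline{\alpha_j(p)}}{p^s}\Big)^{-1}.$$
On the tempered set $\Re\mu=0$ let $d\nu=c_n\,d\mu/\prod_{i\ne j}\Gamma_{\mathbb R}(\mu_i-\mu_j)$, with $c_n>0$ fixed by Proposition 3.1.

A *test function* $h(\mu)$ is the spherical transform of some $f_h\in C_c^\infty(O(n)\backslash G(\mathbb R)/O(n)\mathbb R_+)$. We fix a large number $\kappa=\kappa(n)\ge3$, specified in §4, and set
$$H(\mu)=\Big|h(\mu)\prod_i\Gamma_{\mathbb R}(\kappa+\mu_i)\Big|^2,\qquad v_\pi=w_\pi H(\mu_\pi),\qquad dv=H\,d\nu .$$

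A *Hecke polynomial* $B(\pi)$ is the eigenvalue of an element $f_B$ of the spherical Hecke algebra at the primes other than $3$. It has *size at most $S$* if $|f_B|\le S$ and, for every $g$ in the support of $f_B$, some integer $1\le d\le S$ makes $dg$ and $dg^{-1}$ integral. Then $\|f_B\|_1\ll S^{O(1)}$. Sums, products and conjugates of two such polynomials have size $O(S^{O(1)})$.

Let $\mathbf E$ denote expectation when the $\alpha(p)$, $p\ne3$, are the eigenvalues of independent Haar random elements of the unitary group $\mathrm U(n)$. Define
$$Z_B(s,s')=\int\Gamma(s,\mu)\Gamma(s',-\mu)\,dv\cdot\sum_{m,m'}\frac{\mathbf E[B\,\lambda(m)\overline{\lambda(m')}]}{m^sm'^{s'}}.$$
This continues to $\Re s,\Re s'\ge3/8$, with at most a simple pole along $s+s'=1$.

**Theorem 1.1.** *There is $\delta=\delta(n)>0$ with the following property. Let $h$ be a test function, $T_0\ge1$, and $B$ a Hecke polynomial of size at most $q^\delta$. Then for real $|t|,|t'|\le T_0$,*
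$$\sum_{\pi\in\mathcal F(q)}v_\pi B(\pi)\Lambda_\pi(\tfrac12+it)\overline{\Lambda_\pi(\tfrac12+it')}
=Z_B(\tfrac12+it,\tfrac12-it')+C^{i(t'-t)}Z_B(\tfrac12+it',\tfrac12-it)+O_{h,T_0}(q^{-\delta}).$$
*At $t=t'$ the main term is defined by continuity.*

**Remark 1.2.** Taking $B=1$ and $t=t'=0$ gives
$$\sum_\pi v_\pi|\Lambda_\pi(\tfrac12)|^2=a_h\log q+b_h+O(q^{-\delta}),$$
$$a_h=\frac{2(n-1)}3\prod_{j=2}^r(1-3^{-j})\zeta(j)\int|\Gamma(\tfrac12,\mu)|^2dv .$$
A single power of $\log q$ is the growth predicted by unitary symmetry.

**Remark 1.3.** We do not estimate Kloosterman sums. Instead we regard the Bump–Friedberg integral [BF] as a linear functional on $\mathcal H_q$ and compute its norm. Integral representations have been used in this spirit for Rankin–Selberg moments in [Bl12, Ja, JN, Ya]. The main new ingredient is Proposition 4.1, which bounds the contribution of the cusps uniformly in $q$.

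### 1.4. Central values and zeros

Let $\Omega\subset\mathcal U$ be a bounded open set containing a tempered point, and put $\mathcal F(q,\Omega)=\{\pi\in\mathcal F(q):\mu_\pi\in\Omega\}$. Let $N(\pi)$ count the zeros of $\Lambda_\pi$ with $|\Im s|\le T_0$, with multiplicity. Let $N_0(\pi)$ count the distinct ones that lie on the critical line and have odd order.

**Theorem 1.4.** *Given $n$, $\Omega$ and $T_0\ge 1$, there are $c,K>0$ such that the following hold for all large primes $q$ and all real $|t|\le T_0$.*

1. *At least $c\,|\mathcal F(q,\Omega)|$ members of $\mathcal F(q,\Omega)$ have $L(\frac12+it,\wedge^2\pi)\ne0$.*
2. *For at least $c\,|\mathcal F(q,\Omega)|$ members, $\Lambda_\pi$ has a zero $\frac12+i\gamma$ of odd order with $t<\gamma<t+K/\log q$.*
3. $\displaystyle\sum_{\pi\in\mathcal F(q,\Omega)}N_0(\pi)\ge c\sum_{\pi\in\mathcal F(q,\Omega)}N(\pi).$

*Moreover $|\mathcal F(q,\Omega)|\asymp q^n$.*

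**Remark 1.5.** Part (2) with $t=0$ produces low-lying zeros on the critical line. We have not tried to optimize $c$ or $\delta$. The proof does not cover odd $n$, nor the symmetric square and adjoint families.

### 1.5. Outline

In §2 we express $\Lambda_\pi$ as the Mellin transform of a period $J_Y$. In §3 we record an orthogonality relation for short Hecke polynomials. In §4 we show that $J_Y$ comes essentially from a compact region. On that region the second moment depends on $q$ only through one congruence. In §5 this allows us to replace $q$ by a prime $Q\to\infty$, for which §3 suffices. In §6 we introduce a mollifier, in §7 we control the weights, and in §8 we prove Theorem 1.4.

All implied constants may depend on $n$, and $q$ is always large.

## 2. Preliminaries on Automorphic Forms

Let $U$ be the upper triangular unipotent group, with $\psi(u)=\psi(\sum u_{i,i+1})$, and let $P$ be the stabilizer of $e_n$. Put $b_i=e_{2i}$ and $b_i'=e_{2i-1}$. Let $V_1$ and $V_2$ be the spans of the $b_i$ and of the $b_i'$. Put $G'=\mathrm{GL}(V_1)\times\mathrm{GL}(V_2)$, with elements $g=(g_1,g_2)$.

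### 2.1. Cusp forms

We use the following facts on simple supercuspidal representations; see [KL], [AL, §3.3] and [PS, Theorem 5.8]. The irreducible representations of $G(\mathbb Q_3)$ containing $\chi$ are supercuspidal, and are unramified twists of one another. In each of them the $\chi$-eigenspace is a line. With $d_3=\operatorname{diag}(3^{1-n},\dots,3^{-1},1)$, the corresponding Whittaker function $W_3$ can be normalized so that $W_3(ud_3k)=\psi(u)\chi(k)$. Its restriction to $P$ is supported on $Ud_3(I\cap P)$.

In particular $\mathcal H_q$ is cuspidal. The central character of $\pi\in\mathcal F(q)$ is trivial at infinity and odd at $3$, so it is odd, hence ramified, at $q$. Thus $\pi_q$ is induced from a character of conductor $q$ and an unramified representation of $\mathrm{GL}(n-1)$. By newform theory and multiplicity one,
$$\mathcal H_q=\bigoplus_{\pi\in\mathcal F(q)}\mathbb C\phi_\pi .$$

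We normalize $\phi_\pi$ to have Whittaker function $W_{\mu_\pi}\prod_pW_p$, where $W_p(1)=1$ for $p\ne3$ and $W_\mu$ is the completed spherical Whittaker function. For $p\nmid 3q$, Shintani's formula expresses $W_p$ on the torus through the Schur polynomials $s_\ell(\alpha(p))$. The same formula holds at $q$ on the torus of $P$, with $\alpha_n(q)=0$ [Ma13, Mi].

Give $K_1(q)$ and the other $G(\mathbb Z_p)$ volume one. Apply the Rankin–Selberg integral, with the indicator function of $e_n+q\mathbb Z_q^n$ at $q$ and Stade's formula [St02] at infinity. Since this indicator function has integral $q^{-n}$, taking residues gives
$$\|\phi_\pi\|^2=c\,q^n\mathcal L_\pi=c/w_\pi,\qquad c=c(n)>0.\tag{2.1}$$

We also need a classical description of $\mathcal H_q$. Let $\mathcal V_3$ be the space of functions on $G(\mathbb Z_3)$ that transform on the right by $\chi$. They factor through $G(\mathbb Z/9\mathbb Z)$. Put $\mathcal V=\ell^2(\mathbb F_q^n)\otimes\mathcal V_3$, with the unitary action
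$$(\tau(\gamma)F)(a,k)=F(a\gamma,\gamma^{-1}k),\qquad\gamma\in G(\mathbb Z).$$
For $\phi\in\mathcal H_q$ and $g\in G(\mathbb R)$ define $\phi(g)(a,k)=\phi(gkk_q)$, where $k_q\in G(\mathbb Z_q)$ satisfies $ak_q\equiv e_n$. Put $\phi(g)(0,k)=0$. Then
$$\phi(\gamma g)=\tau(\gamma)\phi(g),\qquad\|\phi\|^2=\int_{G(\mathbb Z)\mathbb R_+\backslash G(\mathbb R)}\|\phi(g)\|_{\mathcal V}^2\,dg .$$

### 2.2. The Bump–Friedberg integral

Let $\phi$ be a cusp form with Whittaker function $W$, and let $\Phi$ be a Schwartz function on $V_1(\mathbb A)$. Write $\omega_s(g)=|\det g_2/\det g_1|^{\kappa-1/2}|\det g_1|^s$. Bump and Friedberg [BF] (see also [Ma15]) proved that for large $\Re s$,
$$\int_{G'(\mathbb Q)\backslash G'(\mathbb A)}\phi(g)\sum_{0\ne v\in V_1(\mathbb Q)}\Phi(vg)\,\omega_s(g)\,dg=\int_{(U\cap G')(\mathbb A)\backslash G'(\mathbb A)}W(g)\Phi(e_ng)\,\omega_s(g)\,dg.\tag{2.2}$$
We take $\phi=\phi_\pi$ and make the following choices.

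* At infinity, $\Phi(v)=e^{-\pi|v|^2}$. By Stade's theorem [St01] (see also [HJ]), the local integral is $\Gamma(s,\mu)\prod_i\Gamma_{\mathbb R}(\kappa+\mu_i)$, up to a non-zero constant depending only on $n$.

* At $p\nmid3q$, $\Phi$ is the indicator function of $V_1(\mathbb Z_p)$. The local integral is
$$\sum_{\ell_1\ge\dots\ge\ell_n\ge0} s_\ell(\alpha(p))\,p^{-\kappa(\ell_1-\ell_2+\cdots-\ell_n)-s(\ell_2+\ell_4+\cdots+\ell_n)}=L_p(\kappa,\pi)L_p(s,\wedge^2\pi).$$

* At $q$, $\Phi$ is the indicator function of $e_n+qV_1(\mathbb Z_q)$. This restricts $g$ to $(P\cap G')(K_1(q)\cap G')$. We obtain the same sum with $\alpha_n(q)=0$, multiplied by $(q^r-1)^{-1}$ when $G'(\mathbb Z_q)$ has volume one.

* At $3$, $\Phi_3(v)=\pm1$ for $v\in\pm e_n+3V_1(\mathbb Z_3)$, and $\Phi_3(v)=0$ otherwise. The integrand is supported on $\pm(G'\cap Ud_3I)$, and both $W_3$ and $\Phi_3$ are odd. Conjugation by $\operatorname{diag}((-1)^i)$ fixes $G'$ and inverts $\psi|_U$ and $\chi|_I$. Hence on $G'\cap Ud_3I$ each value of $W_3$ is a root of unity of odd order equal to its inverse, so it is $1$. The local integral is therefore $c\,3^{r(r-1)s}$ with $c=c(n)>0$.

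Let $\mathcal D$ be a fundamental domain, inside a Siegel set, for $G'(\mathbb Z)$ acting on $\{g\in G'(\mathbb R):|\det g_1|=1\}$. For $Y=3^{r(r-1)}\rho^r$ with $\rho>0$, define
$$J_Y(\phi)=Y^{-1/2}\int_{\mathcal D}|\det g_2|^{\kappa-1/2}\int_{G'(\mathbb Z_3)}\sum_{v\in V_1(\mathbb Z)}\phi(g)(v,k)\,\Phi_3(vk)\,e^{-\pi|vg|^2/\rho^2}\,dk\,dg .$$
On the left of (2.2), integration over $G'(\mathbb Z_q)$ also produces the factor $(q^r-1)^{-1}$. Thus
$$\int_0^\infty J_Y(\phi_\pi)Y^{1/2-s}\frac{dY}Y=c\prod_i\Gamma_{\mathbb R}(\kappa+\mu_i)\,L(\kappa,\pi)\,\Lambda_\pi(s),\qquad c=c(n)\ne0.\tag{2.3}$$
Note that $|L(\kappa,\pi)|\asymp1$.

### 2.3. The functional equation

The function $\Phi_3$ vanishes at $0$ and has mean zero. By Poisson summation and the rapid decay of $\phi_\pi$, the period $J_Y(\phi_\pi)$ decays rapidly as $Y\to0$ and as $Y\to\infty$. Hence $\Lambda_\pi$ is entire and rapidly decreasing in vertical strips.

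The functional equation is due to Shahidi [Sh]. The local $L$-factors and conductors in it are those of the Langlands parameters [He]. At $q$ the conductor is $q^{n-1}$. At $3$ the parameter is irreducible with ramified determinant, so no unramified twist of it is symplectic, and the $L$-factor is $1$. This gives (1.1).

Put
$$\Theta_\pi(Y)=\sum_m\frac{\lambda_\pi(m)}{\sqrt m}V_{\mu_\pi}\Big(\frac mY\Big),\qquad V_\mu(y)=\frac1{2\pi i}\int_{(3)}\Gamma(s,\mu)y^{1/2-s}ds.$$
Mellin inversion and (1.1) give
$$\Lambda_\pi(\tfrac12+it)=\int_0^\infty\Theta_\pi(Y)Y^{-it}\frac{dY}Y,\qquad\Theta_\pi(Y)=\varepsilon_\pi\overline{\Theta_\pi(C/Y)}.\tag{2.4}$$
By (2.3),
$$J_Y(\phi_\pi)=c\prod_i\Gamma_{\mathbb R}(\kappa+\mu_i)\,L(\kappa,\pi)\,\Theta_\pi(Y).\tag{2.5}$$

### 2.4. The main term

**Lemma 2.1.** *For $B$ of size at most $S$, the quotient $Z_B(s,s')/\zeta(s+s')$ is holomorphic in $3/8\le\Re s,\Re s'\le3$. It is $\ll_h S^{O(1)}e^{-(|\Im s|+|\Im s'|)/2}$ there.*

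*Proof.* Let $a_1\ge\dots\ge a_n$ have sum zero, and let $y$ be real. We claim that
$$\sum_i|a_i|+\sum_{i<j}|a_i+a_j+y|\ge\sum_{i<j}(a_i-a_j)+r|y|.\tag{2.6}$$
Drop the absolute values, using the sign $+$ for $i\le r$ in the first sum and for $i+j\le n$ in the second, and the sign $-$ for $i>r$ and for $i+j\ge n+2$. These terms add up to $\sum(n+1-2i)a_i=\sum_{i<j}(a_i-a_j)$. The terms with $i+j=n+1$ contribute at least $r|y|$. This proves (2.6). By Stirling's formula, the archimedean integrand is therefore at most $|h(\mu)|^2(1+|\mu|)^{O(1)}e^{-(|\Im s|+|\Im s'|)/2}$.

Next, $\lambda(p^j)$ is the sum of the $s_\ell$ with $\ell=(l_1,l_1,\dots,l_r,l_r)$ and $\sum l_i=j$. Schur polynomials are orthonormal, so for $B=1$ the Dirichlet series is
$$\prod_{p\ne3}\prod_{j=1}^r\big(1-p^{-j(s+s')}\big)^{-1}.$$
A general $B$ is a combination of $S^{O(1)}$ double cosets. Each changes the Euler factors only at the primes dividing some $d\le S$. Each new factor is holomorphic, and is bounded by a constant times the supremum of the local polynomial. ∎

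## 3. The Orthogonality Relation

For $W_0\in C_c^\infty(U(\mathbb R)\mathbb R_+\backslash G(\mathbb R)/O(n),\psi)$, let $W_0^\sharp(\mu)=\int W_0\overline{W_\mu}$ be its Lebedev–Whittaker transform. The next statement is the Kuznetsov formula in a range where no Kloosterman sums occur; compare [Bl23].

**Proposition 3.1.** *There is $\delta_0=\delta_0(n)>0$ such that the following holds. Let $h$ be a test function or the constant $1$, let $q$ be large in terms of $W_0$ and $h$, and let $B$ have size at most $q^{\delta_0}$. Then*
$$\sum_{\pi\in\mathcal F(q)}w_\pi|W_0^\sharp(\mu_\pi)|^2h(\mu_\pi)B(\pi)=\mathbf E[B]\int|W_0^\sharp|^2h\,d\nu .$$

*Proof.* Let $W^0=W_0\prod_pW_p^0$, where $W^0_p$ is supported on $UG(\mathbb Z_p)$, $UK_1(q)$ or $Ud_3(\pm I)$ as appropriate, and agrees there with $W_p$. The Poincaré series $\mathcal P(g)=\sum_{\gamma\in U(\mathbb Q)\backslash G(\mathbb Q)}W^0(\gamma g)$ lies in $\mathcal H_q$. Unfolding shows that $\langle\mathcal P,\phi_\pi\rangle$ is a fixed multiple of $W_0^\sharp(\mu_\pi)$.

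Let $W^1=R(f_h\otimes f_B)W^0$, where $R$ is the right regular representation. By (2.1), the left side of the proposition is a fixed multiple of
$$\int_{U(\mathbb Q)\mathbb R_+\backslash G(\mathbb A)}\ \sum_{\gamma\in U(\mathbb Q)\backslash G(\mathbb Q)}W^1(\gamma g)\overline{W^0(g)}\,dg .$$
Take $g$ in a fixed compact set, with $g_q\in K_1(q)$. If $\gamma$ contributes, then $e_n\gamma\equiv e_n\bmod q$, while the entries of $e_n\gamma$ have numerators and denominators $\ll q^{O(\delta_0)}$. Hence $\gamma\in P(\mathbb Q)$.

By Fourier expansion on the mirabolic subgroup, the sum of $W^1(\gamma g)$ over $U(\mathbb Q)\backslash P(\mathbb Q)$ has Whittaker coefficient $W^1(g)$. So the integral is the product of the local inner products of $W^1$ and $W^0$. The finite places give a fixed multiple of $\mathbf E[B]$, by Shintani's formula. The real place gives a fixed multiple of $\int|W_0^\sharp|^2h\,d\nu$, by Parseval's formula for the Lebedev–Whittaker transform [Wa, GK12]. We choose $c_n$ so that the constants match. ∎

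Let $\mathcal X$ be the product of $\mathcal U$ with the following compact spaces, one for each $p\ne3$: the multisets of $n$ numbers of modulus in $[p^{-1/2},p^{1/2}]$ that are stable under $\alpha\mapsto1/\bar\alpha$. Each $\pi\in\mathcal F(q)$ gives a point of $\mathcal X$, with an arbitrary choice of the coordinate at $q$.

**Corollary 3.2.** *For $F\in C_c(\mathcal X)$ we have $\sum_\pi w_\pi F(\pi)\to\int\mathbf E[F]\,d\nu$ as $q\to\infty$.*

*Proof.* The measures with weights $w_\pi|W_0^\sharp|^2$ have bounded mass. The products $hB$ span a dense subspace of $C_0(\mathcal X)$, by Stone–Weierstrass. Finally, $W_0^\sharp$ can be made non-zero at any given $\mu$, so a partition of unity finishes the proof. ∎

## 4. Bounds for the Period

By reduction theory, each $g\in\mathcal D$ is a diagonal matrix times an element of a fixed compact subset of $G'(\mathbb R)$. The diagonal matrix multiplies $b_i$ by $x_i$ and $b_i'$ by $y_i$, where
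$$x_1\le\dots\le x_r,\qquad y_1\le\dots\le y_r,\qquad x_1\cdots x_r=1.$$
We call $x_i$ and $y_i$ the *lengths* of $b_i$ and $b_i'$. Put
$$D=\prod_i\max\Big(\frac{x_i}{y_i},\frac{y_i}{x_i}\Big),\qquad\mathcal D_T=\{g\in\mathcal D:Dx_r<T\}.$$
Let $J_Y^T$ be the integral $J_Y$ restricted to $\mathcal D_T$. Note that $J_Y^1=0$.

**Proposition 4.1.** *If $\kappa$ is large in terms of $n$, then for all $Y>0$, $T\ge1$ and $\phi_0\in\mathcal H_q$,*
$$(J_Y-J_Y^T)(R(f_h)\phi_0)\ll_h T^{-1/5}\min(1,Y)\,(1+Y/q^r)^{1/2}\,\|\phi_0\|.$$
*The implied constant is independent of $q$.*

Throughout the proof, $\|\phi_0\|=1$ and $\phi=R(f_h)\phi_0$.

### 4.1. Approximate invariance

For distinct basis vectors $e,e'$, let $E=E(e\to e')$ be the matrix unit sending $e$ to $e'$. Let $L_E$ be the length of $e$ divided by the length of $e'$. Put
$$\mathcal N^2=\prod_E\max(1,L_E).$$

**Lemma 4.2.** *Let $E_1,\dots,E_A$ be such matrix units, with $E_iE_j=0$ for all $i,j$. Let $\Delta_j=\tau(1+c_jE_j)-1$ with $c_j\in\{1,9\}$. Then*
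$$\|\Delta_1\cdots\Delta_A\phi(g)\|\ll_A\mathcal N\prod_j\min(1,L_{E_j}^{-1}).$$

*Proof.* Counting entry by entry, $O(\mathcal N^2)$ elements $\gamma\in G(\mathbb Z)$ have $g^{-1}\gamma g$ in a given compact set. So for any compact set $\mathcal K$, the integral of $\|\phi_0\|_{\mathcal V}^2$ over $g\mathcal K$ is $O(\mathcal N^2)$. Since $\phi=R(f_h)\phi_0$, every left-invariant derivative of $\phi$ is $O(\mathcal N)$ on $g\mathcal K$.

The $\Delta_j$ commute and have norm at most $2$, so we may discard those with $L_{E_j}<1$. What remains is a mixed finite difference of $u\mapsto\phi((1+\sum u_jc_jE_j)g)$ over the unit cube. Since $g^{-1}E_jg\ll L_{E_j}^{-1}$, the corresponding derivative satisfies the stated bound. ∎

### 4.2. The condition at 3

Let $\mathfrak u_j$ be the $\mathbb Z$-span of the units from $\{b_i,b_i':i>j\}$ to $\{b_i,b_i':i\le j\}$. Let $\mathfrak u_j'$ be the $\mathbb Z$-span of the units from $\{b_i':i\ge j\}$ to $\{b_i:i\le j\}$.

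**Lemma 4.3.** *For $1\le j<r$, no non-zero vector of $\mathcal V_3$ is fixed by $1+\mathfrak u_j$. For $1\le j\le r$, any vector of $\mathcal V_3$ fixed by $1+\mathfrak u_j'$ vanishes on $G'(\mathbb Z_3)$.*

*Proof.* Let $\mathfrak u$ be the $\mathbb Q_3$-span of either module. Suppose a fixed vector is non-zero at $k$. Then $\chi$ is trivial on $1+(\mathfrak P\cap k^{-1}\mathfrak uk)$. The lattice dual to $\mathfrak P$ under $\psi_3(\frac13\operatorname{tr}XX')$ is $\mathfrak A$. So some $\eta\in\Pi^{-1}+\mathfrak A$ satisfies $\operatorname{tr}(k\eta k^{-1}\mathfrak u)=0$.

The inverse of any element of $\Pi^{-1}+\mathfrak A$ lies in $I\Pi$, and thus has an Eisenstein characteristic polynomial. In the first case $k\eta k^{-1}$ preserves the span of $\{b_i,b_i':i\le j\}$, which contradicts irreducibility.

In the second case let $k\in G'(\mathbb Z_3)$. We may replace $\eta$ by its component that interchanges $V_1$ and $V_2$. This preserves both membership of $\Pi^{-1}+\mathfrak A$ and the trace condition. The invertible matrix $k\eta k^{-1}$ then maps the span of $b_1,\dots,b_j$ into the span of $b_1',\dots,b_{j-1}'$, which is impossible. ∎

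### 4.3. The values of $\phi$ on $V_1$

Fix $g\in\mathcal D$, $k\in G'(\mathbb Z_3)$ and $1\le l\le r$. Let $\mathcal A_l$ be the set of $a=\sum_{i\le l}a_ib_i\in\mathbb F_q^n$ with $a_l\ne0$. Put
$$m_l^2=\sum_{a\in\mathcal A_l}|\phi(g)(a,k)|^2,$$
$$\xi_1=\max\Big(1,\max_i\frac{y_i}{x_i}\Big),\qquad\xi_2=\frac{x_r}{x_l},\qquad\xi_3=\max\Big(1,\frac{x_l}{qx_1}\Big).$$

**Lemma 4.4.** *For every $A\ge1$,*
$$m_l\ll_A\mathcal N\xi_1^{-A},\qquad m_l\ll_A\mathcal N\big(D^2\xi_2^{-1/r}\big)^A,\qquad m_l\ll_A\mathcal N\big(D^2\xi_3^{-1/2r}\big)^A.\tag{4.1}$$
*Moreover*
$$m_l^2\ll\mathcal N^2D\,(\xi_2\xi_3)^r\,x_r^{-r}.\tag{4.2}$$

*Proof.* Write $\Delta_E=\tau(1+E)-1$ and take $A$ integral. On the finite-dimensional unitary representation $\mathcal V_3$, the operators $\Delta_E$ and $\Delta_E^A$ have the same kernel. So Lemma 4.3 gives
$$|F(k)|^2\ll_A\sum_E\|\Delta_E^AF\|^2\qquad(F\in\mathcal V_3),\tag{4.3}$$
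where $E$ runs over the units of any one $\mathfrak u_j$ or any one $\mathfrak u_j'$. Since $m_l\ll\mathcal N$, each bound in (4.1) is trivial when its $\xi_i$ equals $1$.

For the first bound choose $j$ with $y_j/x_j=\xi_1$. The units of $\mathfrak u_j'$ have $L_E\ge\xi_1$, and $1+E$ fixes every $a\in\mathcal A_l$. Apply (4.3) for each $a$, sum, and use Lemma 4.2.

For the second choose $j\ge l$ with $x_{j+1}/x_j\ge\xi_2^{1/r}$. The units of $\mathfrak u_j$ have $L_E\ge\xi_2^{1/r}D^{-2}$, and $1+E$ again fixes every $a\in\mathcal A_l$. The same argument applies.

For the third let $j$ be the least index with $x_{j+1}/x_j\ge\xi_3^{1/2r}$. Then $j<l$ and $x_j\le x_1\xi_3^{1/2}$. Restrict $\phi(g)$ to those $a\in\mathbb F_q^n$ whose $b_l$-coordinate is non-zero. This set is stable under $1+\mathfrak u_j$, so we may decompose the restriction into eigenvectors for that group. Each eigencharacter is a product of two characters. The first has the form
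$$1+E(e\to e')\mapsto\exp(2\pi i\,a_e\zeta_{e'}/q),\qquad a_{b_l}\ne0,$$
for some vector $\zeta$ modulo $q$. The second occurs in $\mathcal V_3$, so it is non-trivial and has order dividing $9$.

If $\zeta=0$, some $\Delta_E$ has eigenvalue $\gg1$, and $L_E\ge\xi_3^{1/2r}D^{-2}$. If $\zeta_{e'}\ne0$, take $E=E(b_l\to e')$. Then $1+E$ acts by a non-trivial $9q$-th root of unity, so $\Delta_E$ has eigenvalue $\gg1/q$, while
$$L_E\ge\frac{x_l}{Dx_j}\ge\frac{q\,\xi_3^{1/2}}{D}.$$
In both cases some $\Delta_E$ has eigenvalue $\gg L_E^{-1}D^{-2}\xi_3^{1/2r}$ in absolute value. Orthogonality and Lemma 4.2, applied to $\Delta_E^A$, give the third bound.

For (4.2) let $\Delta_i=\tau(1+9E(b_l\to b_i'))-1$ for $1\le i\le r$. The elements $1+9E(b_l\to b'_i)$ act trivially on $\mathcal V_3$. For $a\in\mathcal A_l$, they act on the fibre $a+V_2(\mathbb F_q)$ by cyclic shifts of the $r$ coordinates. A function $F$ on $\mathbb Z/q\mathbb Z$ satisfies
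$$|F(0)|^2\le\frac2\ell\sum_x|F(x)|^2+2\ell\sum_x|F(x+1)-F(x)|^2$$
for every integer $1\le\ell\le q$. Use this in the $i$-th coordinate with $\ell_i=\lfloor\min(q,\max(1,x_l/y_i))\rfloor$, for every $i$, and sum over the fibres. Lemma 4.2 bounds all the mixed differences, and we get
$$m_l^2\ll\mathcal N^2\prod_i\ell_i^{-1}\ll\mathcal N^2D\prod_i\Big(\frac1q+\frac{x_i}{x_l}\Big).$$
Each factor is at most $2\xi_2\xi_3x_i/x_r$, and $\prod x_i=1$. ∎

Take the geometric mean of these four bounds for $m_l$, giving (4.2) the weight $1-1/2r$ and the others equal weights. In the second and third bounds of (4.1), fix $A$ large in terms of $r$. We obtain a constant $A_0=A_0(n)$ such that, for every $A$,
$$m_l\ll_A\mathcal ND^{A_0}\,\xi_1^{-A}\,\xi_2^{-2r}\,x_r^{-r/2+1/4}.\tag{4.4}$$

### 4.4. Proof of Proposition 4.1

For $v=\sum v_ib_i$ we have $|vg|^2\asymp\sum v_i^2x_i^2$. By Cauchy's inequality, the terms of the $v$-sum in $J_Y$ with $v\bmod q\in\mathcal A_l$ contribute at most $m_l(S_1S_2)^{1/2}$. Here $S_1$ is the sum of the Gaussian over all $v$ with $v_l\ne0$, and $S_2$ is its largest sum over one class modulo $q$. Since $x_1\le1\le x_r$,
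$$S_1\ll\frac\rho{x_l}\Big(1+\frac{x_l}\rho\Big)^{-3r}\prod_{i\ne l}\frac\rho{x_i}\Big(1+\frac{x_i}\rho\Big)\ll\xi_2^{3r}\rho^r\min(1,\rho^{2r}),$$
$$S_2\ll\prod_i\Big(1+\frac\rho{qx_i}\Big)=\prod_i\Big(x_i+\frac\rho q\Big)\ll x_r^{r-1}\Big(1+\frac\rho q\Big)^r.$$
Also $|\det g_2|\asymp\prod y_i\le\xi_1^{2r}/D$. By (4.4) with $A=2r\kappa$, the integrand of $J_Y$, including the factor $Y^{-1/2}$, is
$$\ll\mathcal N\,D^{A_0+1/2-\kappa}\,x_r^{-1/4}\min(1,Y)(1+Y/q^r)^{1/2}.$$

Divide the $x_i$ and $y_i$ into dyadic ranges. Each box has measure $O(\omega)$, where $\omega=\prod_{i<j}x_iy_i/(x_jy_j)$. With $X_i=\log x_i$ and $Y_i=\log y_i$, the triangle inequality gives
$$\log(\mathcal N^2\omega^2)=\sum_{i,j}|X_i-Y_j|-\sum_{i<j}\big(|X_i-X_j|+|Y_i-Y_j|\big)\le r\sum_i|X_i-Y_i|=r\log D.$$
Fix $\kappa\ge A_0+r/2+3$. A box then contributes $\ll(Dx_r)^{-1/4}\min(1,Y)(1+Y/q^r)^{1/2}$. There are $O((j+1)^n)$ boxes with $Dx_r\asymp2^j$. Summing over $2^j\gg T$ proves the proposition. ∎

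**Corollary 4.5.** *Uniformly in $q$ and $Y$,*
$$\sum_\pi v_\pi|\Theta_\pi(Y)|^2\ll_h\min(1,Y,C/Y)^2.$$

*Proof.* By (2.1) and (2.5), the left side is $\asymp\|J_Y\circ R(f_h)\|^2$. Since $\sqrt C\le q^r$, Proposition 4.1 with $T=1$ covers $Y\le\sqrt C$. For the rest use (2.4). ∎

## 5. Proof of Theorem 1.1

### 5.1. A mixed moment

**Proposition 5.1.** *If $\delta=\delta(n)$ is small enough, $B$ has size at most $q^\delta$, and $Y'\le\sqrt C$, then*
$$\sum_\pi v_\pi B(\pi)\Lambda_\pi(\tfrac12+it)\overline{\Theta_\pi(Y')}=\frac1{2\pi i}\int_{(1)}Z_B(\tfrac12+it,s')\,Y'^{\,s'-1/2}ds'+O_h(q^{-2\delta}).$$

*Proof.* Put $Y_0=q^{r-1/4}$, so that $\sqrt C\ll q^{-1/4}Y_0$. Let $T=q^\eta$ with $\eta=\eta(n)$ small. At first let $B$ have size at most $S$, where $S\le T$. For primes $Q\ge q$ define
$$K_Q^*(Y,Y')=\sum_{\pi\in\mathcal F(Q)}v_\pi|L(\kappa,\pi)|^2B(\pi)\Theta_\pi(Y)\overline{\Theta_\pi(Y')}.$$
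Define $K_\infty^*$ in the same way, with $\int\mathbf E[\,\cdot\,]\,dv$ in place of the sum. Let $K_\infty$ be $K_\infty^*$ without the factor $|L(\kappa)|^2$.

**Step 1: the geometric side.** Let $\Psi,\Psi^T\in\mathcal H_Q$ represent the functionals $J_{Y'}\circ R(f_h)$ and $J_{Y'}^T\circ R(f_h)$. By (2.1), (2.5) and Proposition 4.1,
$$K_Q^*(Y,Y')=c\,J_Y(R(f_h\otimes f_B)\Psi),\qquad\|\Psi-\Psi^T\|\ll T^{-1/5},\tag{5.1}$$
with $c=c(n)$. Let $K_Q^T$ be the same expression with $\Psi^T$ in place of $\Psi$.

Let $f$ be the product of $f_h*f_h^*$, $f_B$ and the idempotent attached to $\chi$. Writing out the automorphic kernel gives
$$K_Q^T(Y,Y')=\frac c{\sqrt{YY'}}\int_{\mathcal D}\int_{\mathcal D_T}\iint_{G'(\mathbb Z_3)^2}|\det g_2g_2'|^{\kappa-1/2}\sum_{\gamma\in G(\mathbb Q)}f\big((gk)^{-1}\gamma g'k'\big)\,\Sigma_Q\;dk\,dk'\,dg'\,dg,$$
$$\Sigma_Q=\sum_{\substack{v,v'\in V_1(\mathbb Z)\\ v\gamma\equiv v'\not\equiv0\bmod Q}}\Phi_3(vk)\Phi_3(v'k')\,e^{-\pi|vg|^2/\rho^2-\pi|v'g'|^2/\rho'^2}.$$
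The prime $Q$ appears only in the congruence.

If $\gamma$ contributes, then $d\gamma$ and $d\gamma^{-1}$ are integral for some $d\le S$. So the successive minima of $\mathbb Z^ng$ have ratios $\ll(ST)^{O(1)}$. It follows that $g$, $g^{-1}$, the entries of $\gamma$, and the number of possible $\gamma$ are all $\ll(ST)^{O(1)}$.

**Step 2: the range $Y\le Y_0$.** Here $\rho,\rho'\ll q^{1-1/4r}$. If $\eta$ is small, the terms with $|v|$ or $|v'|$ above $q^{1-1/5r}$ contribute $O(q^{-1})$. For the other terms, the congruence is equivalent to $v\gamma=v'\ne0$, whichever $Q\ge q$ we take. Hence $K_q^T=K_Q^T+O(q^{-1})$. By (5.1) and Proposition 4.1,
$$K_q^*(Y,Y')=K_Q^*(Y,Y')+O(S^{O(1)}T^{-1/5}).\tag{5.2}$$

Now let $Q\to\infty$ with everything else fixed. The summand of $K_Q^*$ is $w_\pi$ times a continuous function on $\mathcal X$, apart from the Euler factor at $Q$. The effect of that factor tends to zero, uniformly for bounded $\mu$. Corollary 4.5, applied to the test function $h(\mu)\sum\mu_i^2$, shows that $|\mu_\pi|>M$ contributes $O_B(M^{-4})$, uniformly in $Q$. By Corollary 3.2, $K_Q^*\to K_\infty^*$. So (5.2) holds with $Q=\infty$.

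The same argument shows that, for fixed $Y$,
$$\sum_{\pi\in\mathcal F(Q)}v_\pi|\Theta_\pi(Y)|^2\delta_{\mu_\pi}\ \longrightarrow\ \mathbf E|\Theta(Y)|^2\,dv\quad\text{weakly.}\tag{5.3}$$
In particular the limit has mass $\ll\min(1,Y)^2$.

**Step 3: the range $Y>Y_0$.** Take $Q=q$ and fix $\gamma$ and $v'$. The $v$-sum in $\Sigma_q$ is either empty or the difference of the Gaussian sums over two cosets of $3qV_1(\mathbb Z)$. Each of these equals $(\rho/3q)^r+O((ST)^{O(1)})$, trivially if $\rho\le q$ and by Poisson summation otherwise. The main terms cancel. The $v'$-sum is $\ll(ST)^{O(1)}Y'$. Thus
$$K_q^T(Y,Y')\ll(ST)^{O(1)}(Y'/Y)^{1/2}.$$
By Corollary 4.5, $\int_0^\infty\|J_Y\circ R(f_h)\|\,dY/Y\ll\log q$. So (5.1) gives
$$\int_{Y_0}^\infty|K_q^*(Y,Y')|\frac{dY}Y\ll(ST)^{O(1)}q^{-1/8}+S^{O(1)}T^{-1/5}\log q.$$

The range $Y<1/q$ contributes $O(S^{O(1)}/q)$ to the integrals of both $K_q^*$ and $K_\infty^*$. Together with (2.4) and (5.2), this gives $\delta_1=\delta_1(n)>0$ such that, for $S\le q^{\delta_1}$,
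$$\sum_\pi v_\pi|L(\kappa,\pi)|^2B(\pi)\Lambda_\pi(\tfrac12+it)\overline{\Theta_\pi(Y')}=\int_0^{Y_0}K_\infty^*(Y,Y')Y^{-it}\frac{dY}Y+O(q^{-\delta_1}).\tag{5.4}$$

**Step 4: removing $L(\kappa,\pi)$.** Let $B_1$ be the Dirichlet series for $1/L(\kappa,\pi)$, truncated at $q^{\delta_2}$. Since $\kappa\ge3$, we have $|B_1L(\kappa)|^2=1+O(q^{-\delta_2})$ on $\mathcal F(q)$ and on $\mathcal X$. Choose $\delta_2$ small in terms of $\delta_1$, and then $\delta$ small in terms of $\delta_2$. Apply (5.4) to $B|B_1|^2$. By Cauchy's inequality, Corollary 4.5 and (5.3), the left side of the proposition equals
$$\int_0^{Y_0}K_\infty(Y,Y')Y^{-it}\frac{dY}Y+O(q^{-2\delta}).$$

Finally,
$$K_\infty(Y,Y')=\frac1{(2\pi i)^2}\int_{(3)}\int_{(3)}Z_B(s,s')Y^{s-1/2}Y'^{\,s'-1/2}\,ds\,ds'.$$
By Lemma 2.1 we may move the contours to $\Re s=3/8$ and $\Re s'=5/8+\epsilon$. This gives $K_\infty\ll S^{O(1)}Y^{-1/8}Y'^{\,1/8+\epsilon}$. So we may extend the $Y$-integral to infinity at a cost $O(S^{O(1)}q^{-1/40})$. Mellin inversion in $Y$ finishes the proof. ∎

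### 5.2. Completion of the proof

Put $A_\pi(t)=\int_0^{\sqrt C}\Theta_\pi(Y)Y^{-it}dY/Y$. By (2.4),
$$\Lambda_\pi(\tfrac12+it')=A_\pi(t')+\varepsilon_\pi C^{-it'}\overline{A_\pi(t')}.$$
Combining this with (1.1) removes the root number:
$$\Lambda_\pi(\tfrac12+it)\overline{\Lambda_\pi(\tfrac12+it')}=\Lambda_\pi(\tfrac12+it)\overline{A_\pi(t')}+C^{i(t'-t)}\,\overline{\Lambda_\pi(\tfrac12+it)}A_\pi(t').$$
Apply Proposition 5.1 to $B$, and its complex conjugate to $\bar B$, and integrate over $Y'$. The range $Y'<1/q$ is negligible on both sides, by Corollary 4.5 and Lemma 2.1. Up to $O(q^{-\delta})$, the moment is
$$\frac1{2\pi i}\int_{(1/2)}\Big(Z_B(\tfrac12+it,\tfrac12-it'+w)+C^{i(t'-t)}Z_B(\tfrac12+it'+w,\tfrac12-it)\Big)C^{w/2}\frac{dw}w .$$

Suppose $t\ne t'$ and move the contour to $\Re w=-1/8$. The new integral is $\ll q^{O(\delta)}C^{-1/16}$. The residue at $w=0$ is the main term of the theorem. The other two poles, at $w=\pm i(t'-t)$, have residues
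$$\pm\frac{C^{i(t'-t)/2}}{i(t'-t)}\cdot\frac{Z_B(s,s')}{\zeta(s+s')}\bigg|_{(s,s')=(\frac12+it,\frac12-it)},$$
which cancel. The case $t=t'$ follows by continuity. ∎

## 6. The Mollifier

We follow Selberg's method [Se]. Write $L(s,\wedge^2\pi)^{-1/2}=\sum\beta_\pi(m)m^{-s}$. Fix $g\in C_c^\infty(\mathbb R)$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Let $z=q^{\delta_3}$ and
$$M_\pi(t)=\sum_m\frac{\beta_\pi(m)}{m^{1/2+it}}\,g\Big(\frac{\log m}{\log z}\Big).$$
For $m<q$, $\beta(m)$ is a Hecke polynomial of size $m^{O(1)}$. We fix $\delta_3=\delta_3(n)\le1/10$ so small that $M(t)^2$ and $|M(t)M(t')|^2$ have size at most $q^\delta$. By (1.1), the function
$$X_\pi(t)=\varepsilon_\pi^{-1/2}C^{it/2}\Lambda_\pi(\tfrac12+it)\,|M_\pi(t)|^2$$
is real. Let $\mathcal I(h)$ be the maximum of $\int|\Gamma(s,\mu)|^2dv$ over $|\Re s-\frac12|\le\frac18$ and $|\Im s|\le T_0+2$.

**Lemma 6.1.** *For $|t|,|t'|\le T_0+1$,*
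$$\sum_\pi v_\pi X_\pi(t)X_\pi(t')\ll\frac{\mathcal I(h)}{(1+|t-t'|\log q)^{1/2}}+O_h(q^{-\delta}),$$
*where the first implied constant does not depend on $h$.*

*Proof.* Apply Theorem 1.1 with $B=|M(t)M(t')|^2$. Write $g(x)=\int\hat g(u)e^{-(1+iu)x}du$ with $\hat g$ rapidly decreasing, and put $w_j=(1+iu_j)/\log z$. The Dirichlet series in $Z_B(s,s')$ becomes the integral, against $\prod_{j=1}^4\hat g(u_j)\,du_j$, of an Euler product in the variables
$$(s_0,s_1,s_2)=(s,\ \tfrac12+it+w_1,\ \tfrac12+it'+w_2),$$
$$(s_0',s_1',s_2')=(s',\ \tfrac12-it+w_3,\ \tfrac12-it'+w_4).$$
Put $(c_0,c_1,c_2)=(1,-\frac12,-\frac12)$. Terms of non-zero degree in $\alpha(p)$ have mean zero, and $\mathbf E|\lambda(p)|^2=1$. So when all real parts are near $\frac12$, the factor at $p\ne3$ is $1+\sum_{i,j}c_ic_jp^{-s_i-s_j'}+O(p^{-5/4})$. The Euler product is therefore a bounded holomorphic function times
$$\prod_{i,j}\zeta(s_i+s_j')^{c_ic_j}.\tag{6.1}$$

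Put $\ell=\log q$ and $\Delta=1+|t-t'|\ell$. Suppose first that $|t-t'|\ge1/\ell$, and take $(s,s')=(\frac12+it,\frac12-it')$. We use the estimate $|\zeta(\sigma+iy)|\asymp\ell/(1+|y|\ell)$, valid for $\sigma-1\asymp1/\ell$ and bounded $y$. For all $y$ we also have $\ell^{-1}\ll|\zeta(\sigma+iy)|\ll\ell$.

Up to factors $\prod_j(1+|u_j|)^{O(1)}$, the pairs $(i,j)=(0,1),(2,0),(1,1),(2,2)$ give zeta values of size $\ell$. Their exponents add up to $-\frac12$. The pair $(0,0)$ gives a value $\ll\ell/\Delta$. The remaining four pairs give values of size $\ell/\Delta$, and their exponents add up to $-\frac12$. Hence (6.1) is $\ll\Delta^{-1/2}\prod_j(1+|u_j|)^{O(1)}$. The archimedean factor is at most $\mathcal I(h)$. The second main term is treated in the same way.

If $|t-t'|<1/\ell$, consider
$$Z_B(\tfrac12+it+w,\tfrac12-it')+C^{i(t'-t)-w}Z_B(\tfrac12+it',\tfrac12-it-w).$$
The poles cancel, so this is holomorphic in $|w|\le2/\ell$. On the boundary the same estimate shows that it is $\ll\mathcal I(h)$. The maximum principle gives the bound at $w=0$. ∎

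**Lemma 6.2.** *For fixed $Y_1>0$, uniformly in $|t|\le T_0+1$,*
$$\sum_\pi v_\pi\Lambda_\pi(\tfrac12+it)M_\pi(t)^2\,\overline{\Theta_\pi(Y_1)}=\int\Gamma(\tfrac12+it,\mu)\overline{V_\mu(1/Y_1)}\,dv+o(1).$$

*Proof.* Apply Proposition 5.1 with $B=M(t)^2$. Let $c(m)$ be the Dirichlet convolution of $\lambda(m)$ with two copies of $\beta(m)g(\log m/\log z)$. Then $c(1)=1$, and $c(m)=0$ for $1<m\le\sqrt z$.

Both $c(m)$ and $\lambda(m)$ are homogeneous of degree $2\operatorname{ord}_p(m)$ in $\alpha(p)$, and both are $O(m^\epsilon)$ on unitary parameters. So on $\Re s'=1$ the Dirichlet series in $Z_B(\frac12+it,s')$ is
$$\sum_m\frac{\mathbf E[c(m)\overline{\lambda(m)}]}{m^{1/2+it+s'}}=1+O(z^{-1/5}).$$
The $s'$-integral then gives $\overline{V_\mu(1/Y_1)}$. ∎

## 7. The Harmonic Weights

We must exclude the possibility that a few forms with very small $\mathcal L_\pi$ carry much of the weight. We do this by showing that the small primes alone force $\mathcal L_\pi\gg1$ for most $\pi$.

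**Lemma 7.1.** *Let $\Omega_0\subset\mathcal U$ be bounded, and suppose that some $W_0^\sharp$ has no zero on its closure. For every $\epsilon>0$ there is $c>0$ such that, for all large $q$,*
$$\sum_{\mu_\pi\in\Omega_0,\ \mathcal L_\pi<c}w_\pi\le\epsilon .$$

*Proof.* Write $D_\pi(s)=\sum a(m)m^{-s}$. The $a(m)$ are multiplicative and non-negative, and $a(p)=|\sum_i\alpha_i(p)|^2$. For $p\ne3$ we have $\mathbf E\,a(p)=1$ and $\mathbf E\,a(p)^2=2$.

Let $y$ be a sufficiently small fixed power of $q$. We use Proposition 3.1 with the inequalities of Markov and Chebyshev. They give $K_0=K_0(\epsilon)$ such that, outside a set of weight $\epsilon$, every $\pi$ with $\mu_\pi\in\Omega_0$ satisfies
$$\sum_{p\le y}\frac{a(p)-1}p\ge-K_0,\qquad\sum_{p\le y^2}\frac{a(p)^2}{p^{3/2}}\le K_0,$$
$$\sum_{p\le y}\frac{a(p)\log p}p\le K_0\log y,\qquad\sum_{y<p\le y^2}\frac{a(p)}p\ge\frac12 .$$

Fix such a $\pi$. The first two conditions give $\prod_{p\le y}(1+a(p)/p)\gg_{K_0}\log y$. Expand this product as a sum of $a(m)/m$ over squarefree $m$. By the third condition and Markov's inequality, at least half of the sum comes from $m\le y^{2K_0}$.

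By the second condition, $a(p)/p=o(1)$ for $y<p\le y^2$. So for fixed $j$, the fourth condition shows that the sum of $a(m)/m$ over products of $j$ distinct primes from $(y,y^2]$ is $\gg_j1$. Take $j\ge2K_0$ and $X=y^j$. Multiplying the two sums gives
$$\sum_{X\le m\le X^3}\frac{a(m)}m\gg_{j,K_0}\log X.$$

The series $D_\pi(s)$ is $L(s,\pi\times\tilde\pi)$ with one Euler factor of degree one removed at each of $3$ and $q$. The convexity bound and a shift of contour give
$$\sum_m\frac{a(m)}m\big(e^{-m/X^3}-e^{-m/X}\big)=2\log X\cdot\operatorname*{Res}_{s=1}D_\pi(s)+O\big(q^{O(1)}X^{-1/2}\big).$$
The weight on the left is non-negative, and it is $\gg1$ on $[X,X^3]$. For $j$ large enough the error is $O(1)$. Hence the residue, and with it $\mathcal L_\pi$, is $\gg_\epsilon1$. ∎

## 8. Proof of Theorem 1.4

### 8.1. Choice of test function

Fix a tempered $\mu_0\in\Omega$. Choose $Y_1$ with $V_{\mu_0}(1/Y_1)\ne0$ and $W_0$ with $W_0^\sharp(\mu_0)\ne0$. Let $\Omega_0\subset\Omega$ be an open neighbourhood of $\mu_0$ on whose closure $W_0^\sharp\ne0$ and $|\Re\mu_i|<\frac14$.

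Let $h_0$ be a smooth symmetric bump function on the tempered set, supported in $\Omega_0$. If its support is close enough to $\mu_0$, the integral in Lemma 6.2, formed with $h_0$, is bounded away from zero for $|t|\le T_0+1$.

By the spherical Paley–Wiener theorem, test functions are dense among symmetric Schwartz functions on the tempered set. By (2.6), all our archimedean integrals have the form $\int|h|^2\,d\mu$ against a function of polynomial growth. So for each $\epsilon\in(0,1)$ there is a test function $h$, close to $h_0$, for which the following hold for large $q$. We abbreviate $\Theta_\pi=\Theta_\pi(Y_1)$.
$$\sum_\pi v_\pi|X_\pi(t)\Theta_\pi|\ge c_0,\qquad\sum_\pi v_\pi|\Theta_\pi|^2\ll1,\tag{8.1}$$
$$\sum_\pi v_\pi X_\pi(t)X_\pi(t')\ll(1+|t-t'|\log q)^{-1/2},\tag{8.2}$$
$$\sum_{\mu_\pi\notin\Omega_0}v_\pi|\Theta_\pi|^2\le\epsilon.\tag{8.3}$$
Here we used Lemmas 6.1 and 6.2 and (5.3). The constant $c_0>0$ and the implied constants are independent of $\epsilon$.

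For $\mathcal S\subset\mathcal F(q)$ write $\mathfrak m(\mathcal S)=\sum_{\pi\in\mathcal S}v_\pi|\Theta_\pi|^2$.

### 8.2. Non-vanishing and sign changes

Let $\mathcal S_1$ be the set of $\pi$ with $\Lambda_\pi(\frac12+it)\ne0$. Cauchy's inequality, (8.1) and (8.2) give $c_0^2\ll\mathfrak m(\mathcal S_1)$.

Next let $\mathcal J=(t,t+K/\log q)$, and let $\mathcal S_2$ be the set of $\pi$ for which $X_\pi$ changes sign in $\mathcal J$. For such $\pi$, the function $\Lambda_\pi(\frac12+iu)$ has a zero of odd order with $u\in\mathcal J$. By (8.2),
$$\sum_\pi v_\pi\Big(\int_{\mathcal J}X_\pi\Big)^2\ll|\mathcal J|^2K^{-1/2},\qquad\sum_\pi v_\pi\Big(\int_{\mathcal J}|X_\pi|\Big)^2\ll|\mathcal J|^2.$$
For $\pi\notin\mathcal S_2$ we have $\int_{\mathcal J}|X_\pi|=|\int_{\mathcal J}X_\pi|$. Therefore
$$c_0|\mathcal J|\le\sum_\pi v_\pi|\Theta_\pi|\int_{\mathcal J}|X_\pi|\ll|\mathcal J|\big(K^{-1/4}+\mathfrak m(\mathcal S_2)^{1/2}\big).$$
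Fix $K$ large. We conclude that $\mathfrak m(\mathcal S_1),\mathfrak m(\mathcal S_2)\ge c_1$, with $c_1\in(0,1)$ independent of $\epsilon$.

### 8.3. Removing the weights

Take $\epsilon=c_1/3$, which fixes $h$. For $\mu_\pi\in\Omega_0$ we have $H(\mu_\pi)|\Theta_\pi|^2\ll1$. By (8.3) and Lemma 7.1, there is $c_2>0$ such that the complement of
$$\mathcal G=\{\pi:\mu_\pi\in\Omega_0,\ \mathcal L_\pi\ge c_2\}$$
has $\mathfrak m$-measure at most $2c_1/3$. Each member of $\mathcal G$ has $\mathfrak m$-measure $O(q^{-n})$. Hence
$$|\mathcal S_1\cap\mathcal G|\gg q^n,\qquad|\mathcal S_2\cap\mathcal G|\gg q^n.$$
On $\Omega_0$ the gamma factor is finite on the critical line, so $L(\frac12+it,\wedge^2\pi)\ne0$ for $\pi\in\mathcal S_1\cap\mathcal G$.

For the upper bound we use the limit multiplicity theorem of Finis and Lapid [FL], for $\mathrm{GL}(n)$ and the places $\{\infty,3\}$. It shows that $O(\operatorname{vol}(\mathcal K)^{-1})$ discrete automorphic representations have a $\mathcal K$-fixed vector and have components at these two places in a given bounded set. Here $\mathcal K$ runs over a non-degenerate family of open subgroups of $\prod_{p\ne3}G(\mathbb Z_p)$, with the Haar measure fixed. The subgroups defined by $K_1(q)$ form such a family and have index $q^n-1$. So $|\mathcal F(q,\Omega)|\asymp q^n$, and parts (1) and (2) follow.

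Finally, apply (2) to $\gg\log q$ disjoint intervals in $[-T_0,T_0]$. This gives
$$\sum_{\pi\in\mathcal F(q,\Omega)}N_0(\pi)\gg q^n\log q.$$
For $\mu_\pi\in\Omega$ we have $|\Lambda_\pi(4)|\gg1$. By (1.1) and the Phragmén–Lindelöf principle, $\Lambda_\pi(s)\ll q^{O(1)}$ on any fixed disc. Jensen's formula therefore gives $N(\pi)\ll\log q$, and part (3) follows. ∎
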